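\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.05in]{geometry}
\usepackage{tikz-cd}
\usepackage{enumitem}
\usepackage[colorlinks]{hyperref}

\newcommand\A{\mathbb{A}}
\newcommand\CC{\mathbb{C}}
\newcommand\QQ{\mathbb{Q}}
\newcommand\ZZ{\mathbb{Z}}
\newcommand\Qb{\overline{\QQ}}
\newcommand\cO{\mathcal{O}}
\newcommand\cH{\mathcal{H}}
\newcommand\cL{\mathcal{L}}
\newcommand\fl{\mathfrak{l}}
\newcommand\fp{\mathfrak{p}}
\newcommand\UU{\mathrm{U}}
\newcommand\St{\mathrm{St}}
\DeclareMathOperator\GL{GL}
\DeclareMathOperator\SL{SL}
\DeclareMathOperator\CH{CH}
\DeclareMathOperator\AJ{AJ}
\DeclareMathOperator\sgn{sgn}
\DeclareMathOperator\ord{ord}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{main}{Main Theorem}
\theoremstyle{definition}
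\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\title{Algebraic cycles of large Hodge level on CM abelian varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The conjectures of Bloch and Beilinson predict that every simple factor of the odd cohomology of a CM abelian variety carries infinitely many independent homologically trivial cycles over $\Qb$. Cycles coming from curves reach only the factors of Hodge level at most three. We prove the prediction in every level when the reflex field of the factor is quadratic over a totally real field of odd degree. The cycles are images of special cycles on ball quotients under Albanese maps.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In 1984, Bloch \cite{Bl} proposed an extension of the Birch and Swinnerton-Dyer conjecture to cycles of higher codimension. For a smooth projective variety $X$ over a number field, he and Beilinson \cite{Be} conjectured that
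\begin{equation}\label{e:BB}
\operatorname{rank}\CH^i(X)_{\hom}=\ord_{s=i}L(H^{2i-1}(X),s).
\end{equation}
Bloch's test case was an abelian variety $A$ with complex multiplication. The $L$-function is then a product of Hecke $L$-functions, and each infinity type that occurs is shared by infinitely many self-dual characters of root number $-1$. So \eqref{e:BB}, applied factor by factor, predicts:
\begin{equation}\label{e:pred}
\begin{gathered}
\text{every simple Hodge substructure $H\subset H^{2i-1}(A,\QQ)$ carries}\\
\text{infinitely many independent homologically trivial cycles over $\Qb$.}
\end{gathered}
\end{equation}

The difficulty of \eqref{e:pred} grows with the \emph{level} of $H$, the largest $|a-b|$ with $H^{a,b}\neq0$. A homologically trivial cycle of dimension $j$ has its Abel--Jacobi class in a Hodge structure of level at most $2j+1$, and correspondences cannot raise the level. In level one, \eqref{e:pred} concerns points and is classical \cite{FJ}. In level three one can use Ceresa cycles of curves \cite{Ha,Bl,BST}. In arbitrary level there are Heegner cycles on Kuga--Sato varieties, but to move them to an abelian variety one needs a case of the Tate conjecture \cite{BDP}. That case is not covered by the recent proof of the Hodge conjecture for CM abelian varieties \cite{OA}. For imaginary quadratic fields, Bajpai and Cavicchi \cite{BC} construct candidate extensions of Hodge structures, though not cycles.

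We prove \eqref{e:pred} in all levels under a parity condition on the \emph{reflex field} of $H$, the CM field over which its Hodge cocharacter is defined. Put
\[
\cH(H)=\varinjlim_L H^1\bigl(L,H\otimes\Qb_p(i)\bigr),
\]
where $L$ runs over large number fields. The $p$-adic Abel--Jacobi map $\AJ$ takes $\CH^i(A)_{\hom}$ to $\cH(H^{2i-1}(A,\QQ))$.

\begin{main}[\ref{t:main}]
Let $A$ be a CM abelian variety over $\Qb$ and let $H\subset H^{2i-1}(A,\QQ)$ be a simple Hodge substructure of level $m$. Suppose that the maximal real subfield of the reflex field $K$ of $H$ has odd degree. Let $p>m+1$ split completely in $K$. Then the span of $\AJ(\CH^i(A)_{\hom})$ contains an infinite-dimensional subspace of $\cH(H)$.
\end{main}

For example, the Fermat fivefold of degree $7$ has a simple factor of level $5$ containing its holomorphic $5$-form. We find infinitely many independent two-dimensional cycles in this factor, and they stay independent modulo everything that correspondences produce from homologically trivial cycles of dimension at most one. The same result holds for the top level of Fermat hypersurfaces of every odd dimension and every large prime degree $\ell\equiv3\pmod4$.

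The proof goes through a statement about individual Hecke characters (Theorem \ref{t:rank one}): a simple zero of the Katz $p$-adic $L$-function of $\chi$ gives a cycle on a CM abelian variety with nonzero class in the Selmer group of $\chi$. We place $\chi$ in the parameter of an endoscopic representation of $\UU(r,r)$, where $m=2r-1$. The $p$-adic arithmetic inner product formula of Disegni and Liu \cite{DL} then gives a nonzero special cycle on an $m$-dimensional ball quotient. A seesaw shows that the cohomology in which its class lies consists of products of one-forms, so the cycle survives in the Albanese variety.

Products of theta series on ball quotients were studied in low degree in \cite{BMM}, and products of two one-forms are the basis of \cite{OA}. We use the same mechanism in the middle degree. Our supply of simple zeros comes from Hida's method \cite{Hi,Hs}. It was applied to cyclotomic derivatives by Burungale \cite{Bu} for twists ramified at $p$ (see also \cite{BD}), whereas we need twists unramified at $p$.

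We do not treat real subfields of even degree; the parity condition is what lets us meet the ramification hypotheses of \cite{DL}. That paper also assumes a hypothesis on Galois representations, which we prove in our case. Like \cite{DL}, we use the endoscopic classification \cite{Mo,KMSW}. The preprint \cite{OA} enters only at the last step, to move cycles from one CM abelian variety to another.

\subsection{Outline}
Sections \ref{s:def} and \ref{s:unitary} fix notation and state the results we quote. Section \ref{s:seesaw} contains the seesaw argument. We construct the endoscopic representation in Section \ref{s:endo}, and arrange in Section \ref{s:zeros} that its $p$-adic $L$-function has a simple zero. The theorems are proved in Section \ref{s:cycles}, and Section \ref{s:ex} treats Fermat hypersurfaces.

\section{Definitions}\label{s:def}

Let $K$ be a CM field of degree $2d$ with $d$ \emph{odd}, let $\Phi$ be a CM type, and let $k=(k_\tau)_{\tau\in\Phi}$ be positive odd integers. Put
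\[
m=2r-1=\max_\tau k_\tau,\qquad I=\{\pm1,\pm3,\dots,\pm m\},
\]
and assume $m\geq3$. Fix a prime $p>2r$ that splits completely in $K$, and an isomorphism $\Qb_p\cong\CC$.

\subsection{Fields}
Choose $\delta\in\cO_K$ with $\bar\delta=-\delta\neq0$. Choose a squarefree $D>0$ such that every prime dividing $2p\operatorname{disc}(K)\operatorname{Nm}(\delta)$ splits in $\QQ(\sqrt{-D})$. Let $E=K(\sqrt{-D})$, with maximal real subfield $F$, and let $\eta$ be the quadratic character of $E/F$. Each $\tau\in\Phi$ has two extensions $\tau',\tau''$ to $E$. They form a CM type of $E$, and we use them to label the real places of $F$. The words \emph{split} and \emph{inert} refer to finite places and to $E/F$. Let $\psi$ be the standard additive character of $\A=\A_F$, and let $d_v$ be the valuation of the different of $F$.

\begin{lemma}\label{l:different}
The extension $E/F$ is unramified at all finite places and split above $2p$, and
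\[
\prod_{v\text{ inert}}(-1)^{d_v}=-1.
\]
\end{lemma}

\begin{proof}
We have $E=F(\sqrt{-D})=F(\delta)$. So a nonsplit finite place $v$ lies over an odd prime that is unramified in $K$ and prime to $\delta$. It is therefore inert, and $d_v=v(\delta\sqrt{-D})$. The element $\delta\sqrt{-D}\in F$ is negative at exactly $d$ real places. Now apply the product formula for $\eta$.
\end{proof}

\subsection{Hecke characters}
Write $\arg(z)=z/|z|$. A unitary Hecke character $\mu$ of $E$ is \emph{symplectic} if $\mu|_{\A^\times}=\eta$. It has \emph{type} $(a;b)$ if its components at $\tau',\tau''$ are $\arg^{a_\tau},\arg^{b_\tau}$; these \emph{exponents} are odd. We call $\mu$ \emph{good} if it is symplectic and unramified above $p$ and at all inert places. Let $V_\mu$ be the $p$-adic Galois character with $L(s,V_\mu)=L(s+\frac12,\mu)$.

There are good characters of every type, and one can prescribe their restrictions to the units at finitely many split places prime to $p$. Indeed, once the conductor is deep at one auxiliary split place, the roots of unity of $E$ impose no condition. In the same way one can prescribe conductor exponent $1$ at a single inert place. A finite-order Hecke character trivial on $\A^\times$ is \emph{anticyclotomic}; it is trivial at each inert place where it is unramified.

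\begin{lemma}\label{l:sign}
A symplectic character $\mu$ of type $(a;b)$, with conductor exponents $c_v$, has root number
\[
\epsilon(\mu)=-\prod_{\tau\in\Phi}\sgn(a_\tau b_\tau)\prod_{v\text{ inert}}(-1)^{c_v}.
\]
In particular, good characters of type $(a;a)$ have root number $-1$, and those of type $(a;-a)$ have root number $+1$.
\end{lemma}

\begin{proof}
Use the additive character $\psi_E(x)=\psi(\operatorname{Tr}_{E/F}\delta x)$. A split place contributes $1$. By \cite[Propositions 2.1, 3.1]{GGP2}, an inert place contributes $(-1)^{c_v+d_v}$, and a real place contributes the sign of the exponent times a sign depending on the image of $\delta$. The last sign is the same at $\tau'$ and $\tau''$. Apply Lemma \ref{l:different}.
\end{proof}

\subsection{\texorpdfstring{$p$}{p}-adic \texorpdfstring{$L$}{L}-functions}
Let $\phi$ run over the finite-order characters of the Galois group of the cyclotomic $\ZZ_p$-extension of $\QQ$. We view them as Hecke characters of $F$ and $E$ through the norm. Let $\Lambda$ be the ring of bounded measures on this group, with values in a large complete discretely valued subfield of $\CC_p$. A nonzero element of $\Lambda$ has finitely many zeros. We write $\ord$ for the order of vanishing at $\phi=1$.

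\begin{definition}\label{d:interp}
Let $\Pi$ be a tempered automorphic representation of $\GL_N(\A_E)$, unramified above $p$. An element $\cL\in\Lambda$ \emph{interpolates} $\Pi$ if $\cL(1)$ is a nonzero multiple of $L(\frac12,\Pi)$ and there are $C,\beta\in\CC_p^\times$ and $u\in\Lambda$, with $u(1)\neq0$, such that
\[
\cL(\phi)=C\beta^t u(\phi)\,\epsilon(\tfrac12,\phi_p)^{-2dN}L(\tfrac12,\Pi\otimes\phi)
\qquad\text{for $\phi$ of conductor $p^t>1$.}
\]
\end{definition}

Here $u$ absorbs omitted Euler factors. If $\chi$ is symplectic of type $(k;k)$ and unramified above $p$, then the measure of Katz and Hida--Tilouine \cite{Ka,HT} restricts to an element $\cL_p(\chi)$ interpolating $\chi$.

\section{Unitary groups and special cycles}\label{s:unitary}

This section collects the results on unitary groups of rank $2r$ that we need.

\subsection{Packets}
A \emph{parameter} is an isobaric sum $\Pi=\boxplus_j\Pi_j$ of conjugate-symplectic cuspidal representations, of total rank $2r$, whose set of exponents at each real place is $I$. It is tempered \cite{Ca}. It is \emph{ordinary} if it is unramified above $p$ and its Satake parameters at each place above $p$ have valuations $e/2$, $e\in I$.

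Let $G=\UU(r,r)$ be the group of the form $\left(\begin{smallmatrix}&1_r\\-1_r&\end{smallmatrix}\right)$, and let $K_v$ be the stabilizer of $\cO_{E_v}^{2r}$. For $t\in F_v^\times$, let $\mathfrak w_t$ be the Whittaker datum that is $\psi_v(tx)$ on the long simple root group; it depends only on $\eta_v(t)$. Relative to $\mathfrak w_1$, the members of the local packet of $\Pi$, on all pure inner forms together, are indexed by the characters $\varkappa_v$ of a component group. Each $\Pi_j$ defines an element $z_j$ of that group.

\begin{enumerate}[label=(U\arabic*)]
\item A tensor product of local members on a global unitary group is discrete automorphic if and only if $\prod_v\varkappa_v(z_j)=1$ for all $j$. It then has multiplicity one \cite{Mo,KMSW}.
\item At a finite place, the $\mathfrak w_t$-generic member has $\varkappa_v(z_j)=\eta_v(t)^{\operatorname{rank}\Pi_j}$; see \cite[\S\S9--10]{GGP1}. By the Casselman--Shalika formula, a $K_v$-spherical member is $\mathfrak w_t$-generic for $v(t)=-d_v$.
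\item At a real place the component group has a basis $(z_e)_{e\in I}$. The members are discrete series, indexed by functions $s\colon I\to\{\pm1\}$ whose numbers of signs give the signature, and
\[
\varkappa_v(z_e)=c\,(-1)^{(e-1)/2}s(e)
\]
for a sign $c$ independent of $v$, $e$ and $s$. The holomorphic member on $\UU(r,r)$ has $s=\sgn$, so that $\varkappa_v(z_e)=\varkappa_v(z_{-e})$. On $\UU(m,1)$, let $D_e$ be the member for which $s$ is $-1$ only at $e$. It contributes a line of Hodge type $(\frac{m-e}2,\frac{m+e}2)$ to cohomology.
\item The equal-rank theta correspondence multiplies $\varkappa_v(z_j)$ by the local root number of $\Pi_j$ \cite{GI,Pa}.
\end{enumerate}

\subsection{The \texorpdfstring{$p$}{p}-adic inner product formula}
Call a cuspidal representation $\pi$ of $G(\A)$ with parameter $\Pi$ \emph{holomorphic} if all its real components are.

\begin{theorem}[{Disegni--Liu, \cite[Theorem 1.4]{DL}}]\label{t:DL1}
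If $\pi$ is holomorphic and $\Pi$ is ordinary, then the $p$-adic $L$-function of $\pi$ restricts to an element $\cL_p(\pi)\in\Lambda$ interpolating $\Pi$.
\end{theorem}

Let $w$ be an inert place unramified over $\QQ$, with residue cardinality $q$. Let $\kappa$ be the character of the Iwahori--Hecke algebra of $K_w$ that is $-1$ on the generator for the long root and takes the trivial value $q^2$ on the others. A representation of $G(F_w)$ is \emph{almost unramified} \cite{Li22} if its Iwahori invariants contain $\kappa$, its Satake parameter contains $\{q,q^{-1}\}$, and it has no $K_w$-fixed vector.

Fix a real place $v_1$ at which $k_\tau=m$. Let $V$ be the hermitian space over $E$ of signature $(m,1)$ at $v_1$, positive definite at the other real places, and split at every finite place except $w$. It exists because $[F:\QQ]$ is even. The Shimura varieties $X$ of $\UU(V)$ of neat level are smooth and projective of dimension $m$ over $E$. For a holomorphic $\pi$, let
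\[
M,\ M'\subset H^m(X_{\Qb},\Qb_p(r))
\]
be the isotypic parts for the theta lift of the finite part of $\pi$ and for its contragredient. They are Poincar\'e dual. Their parameters are $\Pi$ and $\Pi^\vee$, in an order that will not matter.

Suppose that $\rho_f$ has parameter $\Pi$ and occurs in cohomology. By (U1) and (U3), the $e$ for which $D_e\otimes\rho_f$ is automorphic are the exponents at $v_1$ of a single summand $\Pi_j$. We say that $\rho_f$ \emph{belongs to} $\Pi_j$. The hypothesis on Galois representations in \cite[Remark 1.11]{DL} is implied by the following one, \cite[Hypothesis 6.6]{LL}:
\begin{enumerate}[label=(H)]
\item If $\rho_f$ belongs to $\Pi_j$, then the semisimplification of its multiplicity space in $H^m$ is the Galois representation attached to $\Pi_j$.
\end{enumerate}

\begin{theorem}[{Disegni--Liu, \cite[Theorems 1.7, 1.8, Corollary 1.9]{DL}}]\label{t:DL2}
Let $\pi$ be holomorphic with ordinary parameter, almost unramified at $w$, and $K_v$-spherical at the other inert places. Assume \textup{(H)} and $\ord\cL_p(\pi)=1$. Then, at some level, each of $H^1_f(E,M)$ and $H^1_f(E,M')$ contains a nonzero element of $\AJ(\CH^r(X)_{\hom}\otimes\Qb_p)$.
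\end{theorem}

The conditions on $E/F$ and $p$ in \cite{DL} hold by Lemma \ref{l:different} and $p>2r$. The elements in question are the Selmer theta lifts, which are nonzero because their height pairing is. They are combinations of projections of special cycles to $M$ and $M'$. These projections are given by Hecke operators that kill $H^{2r}(X_{\Qb},\Qb_p)$, which makes the cycles homologically trivial.

\section{A seesaw and products of one-forms}\label{s:seesaw}

In this section we show that the extreme cohomology belonging to a character comes from the Albanese variety.

Let $W$ be a skew-hermitian space of odd dimension and $\lambda$ a symplectic character. Kudla's splitting \cite{Ku} gives a Weil representation $\omega_{W,\lambda}$ of $\UU(V)(\A)$, with theta functions $\theta(\varphi)$. If $W=W_1\oplus\dots\oplus W_m$ is an orthogonal sum of lines and $\lambda=\lambda_1\cdots\lambda_m$, then the splittings in the seesaw
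\[
\begin{tikzcd}[row sep=small]
\UU(V)^m \ar[dash]{d}\ar[dash]{dr} & \UU(W)\ar[dash]{d}\ar[dash]{dl}\\
\UU(V) & \prod_i\UU(W_i)
\end{tikzcd}
\]
are compatible \cite{HKS}, and
\begin{equation}\label{e:product}
\theta(\varphi_1\otimes\dots\otimes\varphi_m)=\theta(\varphi_1)\cdots\theta(\varphi_m).
\end{equation}

We recall three facts about Fock models \cite{KV}. Suppose that $W_v$ has signature $(a,b)$ and that $\lambda_v=\arg^{b-a}$. Signs of skew-hermitian lines are normalized so that the following hold.
\begin{enumerate}[label=(F\arabic*)]
\item If $v\neq v_1$, the $\UU(V_v)$-invariants are generated under the Lie algebra of $\UU(W_v)$ by the Gaussian attached to any orthogonal basis of $W_v$.
\item If $v=v_1$ and $(a,b)=(1,0)$, the Fock model is $\CC[x_1,\dots,x_m,y]$. The $x_j$ span a copy of $\fp^+$, and $\fp^-$ acts through the operators $\partial_{x_j}\partial_y$.
\item If $v=v_1$ and $(a,b)=(m,0)$, the Fock model is a direct sum of irreducible representations. It contains $D_{-m}$ exactly once, generated by $\det(x_{ij})$.
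\end{enumerate}

\begin{proposition}\label{p:cup}
Suppose that $\rho_f$ belongs to a character $\lambda$ whose exponent at $v_1$ is $\pm m$. Then the $\rho_f$-isotypic part of $\varinjlim H^m(X,\CC)$ lies in the span of the $m$-fold cup products of classes of degree one.
\end{proposition}

\begin{proof}
By complex conjugation we may assume that the exponent is $-m$. Let $\rho=D_{-m}\otimes\rho_f$ be the automorphic representation, which has multiplicity one. The partial $L$-function of $\rho\times\lambda^{-1}$ is $\zeta_E^S(s)$ times standard $L$-functions that do not vanish at $s=1$. So it has a pole there. By the regularized Siegel--Weil formula \cite{Ic}, \cite[\S\S9--10]{Ym}, such a pole implies that $\rho$ has a nonzero theta lift, with respect to $\lambda$, to some $\UU(W)$ with $\dim W=m$. Equivalently, orthogonal projection of theta functions is a nonzero map
\[
P\colon\omega_{W,\lambda}\longrightarrow\rho .
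\]

At a real place, write the exponent of $\lambda$ as $b-a$ with $a+b=m$. By (F1) and (F3), $\rho_v$ occurs for the signature $(a,b)$. First occurrences in two different Witt towers add up to at least $4r+2$ \cite{SZ}, so $\rho_v$ occurs for no other signature in dimension $m$. Hence $W_v$ has signature $(a,b)$.

Decompose $W=\bigoplus W_i$ into orthogonal lines. Choose symplectic characters $\lambda_1,\dots,\lambda_{m-1}$ such that the exponent of $\lambda_i$ at each real place is minus the sign of $W_i$. Then $\lambda_m=\lambda/(\lambda_1\cdots\lambda_{m-1})$ has the same property. Let $\varphi_\infty$ be $\det(x_{ij})$ at $v_1$ and the Gaussian for this decomposition at the other real places. By (F1) and (F3), there is a finite vector $\varphi_f$ for which the smooth function
\[
g\longmapsto P\bigl(g(\varphi_\infty\otimes\varphi_f)\bigr),\qquad g\in\UU(W)(F)\backslash\UU(W)(\A),
\]
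is not zero. By real approximation it is nonzero at a finite adelic point. Changing $\varphi_f$, we get $P(\varphi_\infty\otimes\varphi_f)\neq0$ with $\varphi_f=\varphi_1\otimes\dots\otimes\varphi_m$.

Let $\xi_1,\dots,\xi_m$ be the basis of $(\fp^+)^*$ dual to the $x_j$. By (F1) and (F2),
\[
\omega_i=\sum_j\theta(x_{ij}\otimes\varphi_i)\,\xi_j
\]
is a holomorphic one-form, where Gaussians are understood at the other real places. By \eqref{e:product},
\[
\omega_1\wedge\dots\wedge\omega_m=\theta(\varphi_\infty\otimes\varphi_f)\,\xi_1\wedge\dots\wedge\xi_m .
\]
So the span of the cup products has nonzero projection to the irreducible $\rho_f$-part. This span is Hecke-stable and the cohomology is semisimple, so it contains that part.
\end{proof}

\section{An endoscopic representation}\label{s:endo}

Let $\chi$ be a good character of type $(k;k)$. In this section we complete $\chi$ to a parameter $\chi\boxplus\sigma$ that satisfies the local conditions of Theorem \ref{t:DL2} and has $L(\frac12,\sigma)\neq0$. For each $\tau$, enumerate
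\[
I\smallsetminus\{\pm k_\tau\}=\{a_{1,\tau},\dots,a_{m-1,\tau}\}.
\]
Fix a split place $\fl\nmid p$.

\subsection{Summands of rank one}

\begin{lemma}\label{l:twist}
Let $\mu$ be symplectic with $\epsilon(\mu)=1$. There is an anticyclotomic $\nu$, unramified outside $\fl$, with $L(\frac12,\mu\nu)\neq0$.
\end{lemma}

\begin{proof}
Consider the Weil representations of $\UU(1)$ on $\mathcal S(\A)$ attached to $\mu$ and to skew-hermitian lines. At each nonsplit place, real or finite, the trivial character occurs for exactly one local line. These lines come from a global one because $\epsilon(\mu)=1$ \cite{HKS,Ya}. For that line, choose $\varphi^{\fl}\neq0$ fixed by the maximal compact subgroup of $\UU(1)(\A^{\fl})$.

Since $F$ is dense in $\A^{\fl}$, we have $\varphi^{\fl}(x_0)\neq0$ for some $x_0\in F$. If $\varphi_{\fl}$ is the characteristic function of a small enough neighborhood of $x_0$, then $\sum_{x\in F}\varphi(x)\neq0$. So this theta function involves some character of $\UU(1)$, necessarily trivial at infinity and unramified outside $\fl$. By the Rallis inner product formula \cite{Ya}, the corresponding twist of $\mu$ has nonzero central value.
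\end{proof}

By Lemmas \ref{l:sign} and \ref{l:twist}, we can fix
\begin{enumerate}[label=$\cdot$]
\item good characters $\mu_j$ of type $(a_j;-a_j)$ with $L(\frac12,\mu_j)\neq0$, for $1\leq j\leq m-1$;
\item a symplectic $\chi'$ of type $(k;k)$, unramified above $p$, with $L(\frac12,\chi')\neq0$.
\end{enumerate}
For $\chi'$ we start from a character with conductor exponent $1$ at one inert place and $0$ at the others.

\subsection{A summand of rank two}
The sum $\Sigma_0=\mu_1\boxplus\chi^{-1}$ has root number $-1$. We change this sign by raising the level, as in \cite[\S1]{Ta}. From now on $w$ is a place, unramified over $\QQ$, whose Frobenius in $E(\zeta_p)/F$ is complex conjugation. It is inert, and $q\equiv-1\pmod p$.

\begin{lemma}\label{l:raise}
There is a conjugate-symplectic cuspidal representation $\Sigma$ of $\GL_2(\A_E)$ such that:
\begin{enumerate}[label=(\alph*)]
\item it has the same exponents as $\Sigma_0$;
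\item it is unramified above $p$, and its Satake parameters there have the same valuations as those of $\Sigma_0$;
\item it is Steinberg at $w$ and unramified at the other inert places;
\item $L(\frac12,\Sigma)\neq0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $J$ be the unitary group of $x\bar x+y\bar y$. It is totally definite, and quasi-split at all finite places. At an inert place the packet of $\Sigma_0$ has two members, each spherical for exactly one of the two classes of hyperspecial subgroups. Automorphy is a single sign condition \cite[Chapter 11]{Ro}, which we can meet by changing the member at one inert place. This gives an automorphic representation $\rho_0$ of $J$. Let $U_0,U_1\subset J(F_w)$ be the stabilizers of two adjacent vertices of the tree, labelled so that $\rho_{0,w}$ is $U_0$-spherical. Away from $w$, fix a neat level at which $\rho_0$ has invariants and which is hyperspecial above $p$ and at the inert places.

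Up to determinants, the weight of $\rho_0$ is $\bigotimes_v\operatorname{Sym}^{b_v}$, where $b_v=\frac12|k_\tau\pm a_{1,\tau}|-1$ at $\tau',\tau''$. The $b_v$ are less than $p$ and not all zero. So the weight is nontrivial and irreducible modulo $p$ as a representation of $\SL_2(\cO_F/p)$. Let $S_0,S_1,S_{01}$ be the modules of $p$-integral algebraic modular forms of this weight, with levels $U_0$, $U_1$, $U_0\cap U_1$ at $w$. We have the sum map and the pair of trace maps
\[
S_0\oplus S_1\xrightarrow{\ \alpha\ }S_{01}\xrightarrow{\ \beta\ }S_0\oplus S_1 .
\]
A form modulo the uniformizer that is invariant under both $U_0$ and $U_1$ is invariant under the derived group of $J(F_w)$. By strong approximation its values are fixed by $\SL_2(\cO_F/p)$, so it is zero. Thus $\alpha$ is injective with torsion-free cokernel. The same argument for the dual weight shows that $\beta$ is surjective.

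Pass to ordinary parts for the normalized Hecke operators at all places above $p$. The representation $\rho_0$ survives, because its parameter is a sum of characters and $p$ splits completely. For an irreducible representation of $J(F_w)$ other than the Steinberg representation, the $U_0\cap U_1$-invariants are the sum of the $U_0$- and $U_1$-invariants. So if no ordinary form is Steinberg at $w$, then $\alpha$, and hence $\beta\alpha$, is an isomorphism on ordinary parts. But a primitive $f\in S_0$ lying in $\rho_0$ has $\beta\alpha(f,0)=((q+1)f,0)$, and $p\mid q+1$. Hence some ordinary form is Steinberg at $w$. Its base change $\Sigma$ satisfies (a)--(c).

With respect to $\psi_E$, the local root numbers of $\Sigma$ and $\Sigma_0$ agree at the real places and are $1$ at all finite places $v\neq w$ of $F$. At $w$ they are $-1$ and $1$. So $\epsilon(\Sigma)=1$.

It remains to obtain (d) by an anticyclotomic twist unramified outside $\fl$, which preserves (a)--(c). Write $\Sigma=\mathrm{BC}(\rho)\otimes\xi$, with $\rho$ cuspidal on $\GL_2(\A)$ and $\omega_\rho\,\xi|_{\A^\times}=1$. Since $\epsilon(\Sigma)=1$, the theorem of Tunnell and Saito gives a quaternion algebra $Q\supset E$ such that the transfer $\rho^Q$ has all its local $\xi^{-1}$-equivariant toric functionals. Choose $0\neq f\in\rho^Q$ transforming by $\xi^{-1}$ under the maximal compact subgroup of $E_v^\times$ for every $v\neq\fl$.

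Suppose that every $Q^1(F_{\fl})$-translate of $f$ vanishes on $\A_E^\times$. By strong approximation, $f$ then vanishes on the kernel of $\eta\circ\mathrm{Nrd}$. This forces $\rho\cong\rho\otimes\eta$, which is false at $w$. So some translate has a nonzero toric period against $\xi\nu$, for an anticyclotomic $\nu$ unramified outside $\fl$. By Waldspurger's theorem \cite{Wa}, $L(\frac12,\Sigma\otimes\nu)\neq0$.
\end{proof}

Set
\[
\sigma=\Sigma\boxplus\mu_2\boxplus\dots\boxplus\mu_{m-1},\qquad \Pi=\chi\boxplus\sigma,\qquad\Pi'=\chi'\boxplus\sigma .
\]
Then $\Pi$ and $\Pi'$ are ordinary parameters, and $L(\frac12,\sigma)\neq0$.

\subsection{The place \texorpdfstring{$w$}{w}}

\begin{lemma}\label{l:w}
The $\mathfrak w_t$-generic member of the packet of $\Pi$ on $G(F_w)$, for $w(t)$ odd, is almost unramified.
\end{lemma}

\begin{proof}
Let $\mathcal I_r$ be the representation induced from $\chi_w^{\otimes(r-1)}\otimes\St$ on $(E_w^\times)^{r-1}\times\UU(1,1)$. Its Satake parameter contains $\{q,q^{-1}\}$, and it has no $K_w$-fixed vector. It is the direct sum of the two members of the packet, which are exchanged by similitudes of odd valuation.

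Identify modules for the Iwahori--Hecke algebra of $K_w$ with representations of the Weyl group. The Iwahori invariants of $\mathcal I_r$ are induced from the sign character of the long simple reflection. For $r=2$ this is the sum of $\sgn$, $\kappa$ and an irreducible representation of dimension two. The two members have equally many Iwahori invariants, so one of them contains both $\sgn$ and $\kappa$. By induction in stages and Frobenius reciprocity, the same holds for all $r\geq2$. Call this member $\pi_w$. It is almost unramified.

Embed $\mathcal I_r$ in an unramified principal series induced from the Borel subgroup $B=TN$. Let $\psi'$ be a generic character of $N(F_w)$ whose restriction to $N(\cO_w)$ is inflated from a generic character over the residue field. It represents $\mathfrak w_t$ with $w(t)=-1$. Consider the vector $f$ supported on $Bw_0N(\cO_w)$ with $f(w_0n)=\psi'(n)$. It lies in the generic constituent of the finite principal series, which is the Steinberg representation. That constituent corresponds to $\sgn$ and occurs once, so $f\in\pi_w$. The Jacquet integral of $f$ against $\psi'$ is $\operatorname{vol}N(\cO_w)\neq0$. Hence $\pi_w$ is $\psi'$-generic.
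\end{proof}

\subsection{Automorphy}

\begin{proposition}\label{p:auto}
There are holomorphic representations $\pi,\pi'$ with parameters $\Pi,\Pi'$ such that $\pi$ is almost unramified at $w$ and $K_v$-spherical at the other inert places.
\end{proposition}

\begin{proof}
For every summand of $\Pi$ or $\Pi'$, the exponents at $\tau'$ and $\tau''$ agree up to sign. By (U3), the holomorphic members at the real places therefore contribute $1$ to each product in (U1). For $\pi'$, take the $\mathfrak w_1$-generic member at every finite place.

For $\pi$, take the prescribed members at the inert places. By (U2) and Lemma \ref{l:w}, they contribute
\[
\Bigl(-\prod_{v\text{ inert}}(-1)^{d_v}\Bigr)^{\operatorname{rank}\Pi_j},
\]
which is $1$ by Lemma \ref{l:different}. So both representations are discrete automorphic. They are cuspidal because they are tempered at infinity.
\end{proof}

\section{Simple zeros of \texorpdfstring{$p$}{p}-adic \texorpdfstring{$L$}{L}-functions}\label{s:zeros}

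In this section we find good characters $\chi$ with $\ord\cL_p(\chi)=1$, and we transfer this property to $\pi$.

\subsection{Hecke characters}
We use Chai's theorem \cite[\S5]{Ch}: on a geometrically connected Hilbert modular variety for $F$ in characteristic $p$, the $\ell$-power Hecke orbit of an ordinary point is Zariski dense, for any prime $\ell$ not dividing $p$ or the level.

\begin{proposition}\label{p:simple}
Infinitely many good characters $\chi$ of type $(k;k)$ satisfy $\ord\cL_p(\chi)=1$.
\end{proposition}

\begin{proof}
Let $\chi$ be any good character of type $(k;k)$, and let $S$ be the set of places of $F$ where it ramifies. Let $\ell$ be a large prime that splits completely in $E$. In this proof $\nu$ denotes an anticyclotomic character unramified outside $\ell$. Each $\chi\nu$ is good, so $\ord\cL_p(\chi\nu)\geq1$ by Lemma \ref{l:sign}. We show that equality holds for some $\nu$. This suffices, since $S$ can be made arbitrarily large.

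We recall the construction of Katz's measure; compare \cite[\S4]{Hs}. Choose $\vartheta\in E$, with positive imaginary part under the CM type, that generates $\cO_E\otimes\ZZ_p$ over $\cO_F\otimes\ZZ_p$. Identify $(x,y)\in F^2$ with $x\vartheta+y\in E$, so that $E^\times\subset\GL_2(F)$. A hat will denote Fourier transform in $y$. Define a Schwartz function $\varphi$ on $\A_E$ by
\begin{align*}
\varphi_v(z)&=\bar z\,e^{-2\pi z\bar z} && (v\mid\infty), &
\varphi_v&=\chi_v^{-1}\mathbf 1_{\cO_{E_v}^\times} && (v\in S),\\
\hat\varphi_v(x,y)&=\phi_v(y/x)\mathbf 1_{\cO_v^\times\times\cO_v^\times}(x,y) && (v\mid p), &
\varphi_v&=\mathbf 1_{\cO_{E_v}} && \text{otherwise}.
\end{align*}
Let $\mathcal G_\phi(g)$ be the value at $s=\frac12$ of
\[
\phi(\det g)\,|\det g|^s\int_{F^\times\backslash\A^\times}\sum_{z\in E^\times}\varphi(tzg)\,\eta\phi^2(t)\,|t|^{2s}\,d^\times t .
\]
On $\SL_2$ this is a holomorphic form of parallel weight one. Its constant term at $\infty$ is zero, and its coefficient at $\beta\gg0$ is a fixed nonzero multiple of $\prod_{v\nmid\infty}W_v(\beta,\phi)$, where
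\[
W_v(\beta,\phi)=\int_{F_v^\times}\hat\varphi_v(t,\beta/t)\,\eta_v\phi_v^2(t)\,d^\times t .
\]
These coefficients are uniformly bounded elements of $\Lambda$. Apply Katz's operator that multiplies the coefficient at $\beta$ by $\prod_{v\mid\infty}\beta_v^{(k_v-1)/2}$. By the $q$-expansion principle we get a measure $\mathcal E$ with values in $p$-adic modular forms of the fixed weight $(k;k)$. At ordinary CM points, Katz's operator agrees up to a period with the Maass--Shimura operator \cite{Ka}. The latter replaces $\bar z$ by a multiple of $\bar z^{k_v}$ in $\varphi_v$.

Choose $\varsigma\in\SL_2(\cO_F\otimes\ZZ_p)$ diagonalizing $E^\times$, in the order given by the CM type. For $h\in\SL_2(F\otimes\QQ_\ell)$, the CM points $x_h=(\vartheta,\varsigma h)$ form the $\ell$-power Hecke orbit of an ordinary point. With the raised archimedean vector, the function $t\mapsto\mathcal G_\phi(t\varsigma h)\chi(t)$ factors through a ring class group of $\ell$-power conductor modulo $\A^\times$. Its Fourier coefficients unfold to the Tate integrals
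\[
\int_{\A_E^\times}\varphi(z\varsigma h)\,\chi\nu\phi(z)\,|z|^s\,d^\times z\ \Big|_{s=1/2}.
\]
The local integrals in $S$ are constants. Those above $p$ are the factors in Katz's interpolation formula. Those above $\ell$ are Euler factors times Laurent polynomials in $\phi(\ell)$. Hence, up to a constant,
\begin{equation}\label{e:CM value}
\mathcal E(x_h)=\sum_\nu Z_{h,\nu}\,\cL_p(\chi\nu),\qquad Z_{h,\nu}\in\Lambda,
\end{equation}
and the sum is finite.

Suppose that $\ord\cL_p(\chi\nu)\geq2$ for all $\nu$. By \eqref{e:CM value}, the value and the derivative of $\mathcal E$ at $\phi=1$ vanish at every $x_h$. If either were nonzero, a multiple of it would reduce to a nonzero section of a line bundle on the ordinary locus, contradicting Chai's theorem. So every $q$-expansion coefficient of $\mathcal E$ vanishes to order at least two.

We exhibit a coefficient that does not. Let $T$ be a finite set of finite places containing $S$, the places above $p$, and those where $\hat\varphi_v\neq\mathbf 1_{\cO_v^2}$. For $v\mid p$ we have $W_v(\cdot,1)=\mathbf 1_{\cO_v^\times}$. For the other $v\in T$, the function $|\cdot|^{1/2}W_v(\cdot,1)$ is the Kirillov function of the section defined by $\varphi_v$ in the irreducible principal series $1\times\eta_v$. This section is nonzero, as one sees by integrating $\varphi_v$ along $F_v^\times\subset E_v^\times$. So for every $v\in T$, the function $W_v(\cdot,1)$ is nonzero on an open set.

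By the theorem on primes in ray classes, there is a $\beta\gg0$ in all these open sets whose divisor outside $T$ is a single prime $\mathfrak q$. The coefficient at $\beta$ is
\[
1+\eta(\mathfrak q)\,\phi(\operatorname{Nm}\mathfrak q)^2
\]
times an element of $\Lambda$ that does not vanish at $\phi=1$. Its order is at most one, because $\log_p\operatorname{Nm}\mathfrak q\neq0$. This is a contradiction.
\end{proof}

\subsection{The endoscopic representation}
Comparison with $\pi'$ lets us avoid constructing a $p$-adic $L$-function for $\Sigma$.

\begin{lemma}\label{l:factor}
If $\ord\cL_p(\chi)=1$, then $\ord\cL_p(\pi)=1$.
\end{lemma}

\begin{proof}
By Theorem \ref{t:DL1} and Definition \ref{d:interp}, there are $u,u'\in\Lambda$, nonzero at $1$, such that
\[
P=u\,\cL_p(\pi)\cL_p(\chi')\qquad\text{and}\qquad Q=u'\,\cL_p(\pi')\cL_p(\chi)
\]
satisfy $P(\phi)=C\beta^tQ(\phi)$ for all $\phi$ of conductor $p^t>1$. Neither $\cL_p(\chi')$ nor $\cL_p(\pi')$ vanishes at $1$, so $Q\neq0$ and $P\neq0$. Since $\phi$ and $\phi^2$ have the same conductor, $P(\phi)Q(\phi^2)=P(\phi^2)Q(\phi)$ for infinitely many $\phi$, hence identically. In the cyclotomic variable $s$, the meromorphic function $P/Q$ is thus invariant under $s\mapsto2s$. It is therefore a nonzero constant, and $\ord P=\ord Q$.
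\end{proof}

\section{Cycles on CM abelian varieties}\label{s:cycles}

In this section we verify (H) for the representation $\pi$ of Proposition \ref{p:auto} and prove the main results.

\subsection{Galois representations}

\begin{lemma}\label{l:H}
Hypothesis \textup{(H)} holds for $\Pi$ and for $\Pi^\vee$.
\end{lemma}

\begin{proof}
The two cases are alike. Let $R=\bigoplus R_i$ be the sum of the Galois representations attached to the summands, and let $N$ be the semisimplified multiplicity space of a $\rho_f$ belonging to $\Pi_j$. By Matsushima's formula, (U1) and (U3), $N$ has the same dimension as $R_j$, and the same Hodge--Tate weights at the embedding defining $X$. The $R_i$ have disjoint sets of weights. So it suffices to show that every irreducible constituent $N_0$ of $N$ is one of the $R_i$.

We use the Eichler--Shimura relation \cite{Wu} for the PEL version of $X$ \cite[\S6]{LL}. It says that, at almost all split places, Frobenius on $N$ is killed by its characteristic polynomial on $R$. Let $\mathcal M$ be the Zariski closure of the Galois image in $\GL(R\oplus N_0)$, a reductive group. By Chebotarev's theorem, for every $g\in\mathcal M$ the eigenvalues of $g$ on $N_0$ are among those on $R$. In particular $\mathcal M$ acts faithfully on $R$.

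The summand of $R$ of rank two has nontrivial monodromy at $w$ \cite{Ca}, and the others are characters. Hence $\mathcal M=\SL_2\cdot Z$ with $Z$ central and diagonalizable. Let $\mathcal T$ be the product of $Z$ and a maximal torus of $\SL_2$. The characters of $\mathcal T$ in $R$ have distinct restrictions to $\mathcal T^\circ$, since $R$ has distinct Hodge--Tate weights. On each connected component of $\mathcal T$, a character occurring in $N_0$ agrees with a character occurring in $R$. The latter is determined by its restriction to $\mathcal T^\circ$, so it is the same for all components. Thus the highest weight of $N_0$ is a weight of some $R_i$. It is then the highest weight of $R_i$, and $N_0\cong R_i$.
\end{proof}

\begin{lemma}\label{l:M}
The Hecke modules $M$ and $M'$ belong to $\chi$ and $\chi^{-1}$, in some order.
\end{lemma}

\begin{proof}
This is \cite[Remark 1.8(3)]{LL}; we recall the reason. Each real component of $\pi$ lifts to the trivial representation of the compact unitary group. By (U1) for $\pi$ and (U4), the local theta lifts at all places satisfy $\prod_v\varkappa_v(z_j)=\epsilon(\Pi_j)$. This is $-1$ for $\chi$, and it is $+1$ for the other summands, whose central values are nonzero. By (U3), replacing the trivial representation at $v_1$ by $D_e$ changes exactly the sign of the summand with exponent $e$. So (U1) holds just when this summand is $\chi$.
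\end{proof}

\subsection{The Albanese map}
By a theorem of Liu \cite[Corollary 4.20]{Li21}, the Albanese varieties of the components of $X$ have complex multiplication. This uses $\dim V\geq3$.

\begin{theorem}\label{t:rank one}
Let $\chi$ be a good character of type $(k;k)$ with $\ord\cL_p(\chi)=1$. There are a finite extension $L/E$, a CM abelian variety $B/L$ of some dimension $g$, a homologically trivial cycle $Z$ of dimension $r-1$ on $B$ with $\Qb_p$-coefficients, and a Galois-equivariant map
\[
H^{2g-m}(B_{\Qb},\Qb_p(g-r+1))\longrightarrow V_\chi
\]
that sends $\AJ(Z)$ to the restriction of a nonzero class in $H^1_f(E,V_\chi)$.
\end{theorem}

\begin{proof}
By Proposition \ref{p:auto} and Lemmas \ref{l:factor} and \ref{l:H}, Theorem \ref{t:DL2} applies to $\pi$. By Lemmas \ref{l:H} and \ref{l:M}, one of $M,M'$, say $M$, has all its Galois constituents isomorphic to $V_\chi$. Choose $Y\in\CH^r(X)_{\hom}\otimes\Qb_p$ with $0\neq\AJ(Y)\in H^1_f(E,M)$.

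The exponent of $\chi$ at $v_1$ is $m$. So by Lemma \ref{l:M} and Proposition \ref{p:cup}, there is a cover $X'\to X$ of deeper level on which every class of $M'$ is a sum of products of classes of degree one. Pull $Y$, $M$ and $M'$ back to $X'$. Let $B$ be the product of the Albanese varieties of the geometric components of $X'$, and let $a\colon X'_L\to B$ be an Albanese map over a large field $L$. Then $M'$ lies in the image of $a^*$. Since $M$ and $M'$ are in perfect duality, $a_*$ is injective on $M$.

The cohomology of $B$ is a semisimple Galois module. So $a_*M$ is a direct summand over $L$, and $M$ is semisimple, hence a sum of copies of $V_\chi$. Choose a projection $M\to V_\chi$ that does not kill $\AJ(Y)$, extend it along $a_*$, and take $Z=a_*Y$.
\end{proof}

\subsection{Proof of the Main Theorem}
Say that a smooth projective variety $Y/\Qb$ is \emph{of CM type} if its cohomology is spanned by the images of algebraic correspondences from CM abelian varieties. On a CM abelian variety, the Tate classes are spanned by Hodge classes \cite{Po}, and the Hodge classes are algebraic \cite{OA}. Let $B$ be a CM abelian variety and $Y$ a variety of CM type. By semisimplicity, every map $H^*(B,\Qb_p(*))\to H^*(Y,\Qb_p(*))$ that is equivariant over some number field is then induced by a cycle with $\Qb_p$-coefficients.

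\begin{theorem}\label{t:main}
Let $Y$ be of CM type and let $H\subset H^{2i-1}(Y,\QQ)$ be a simple Hodge substructure of level $m=2r-1$. Suppose that its reflex field $K$ has degree $2d$ with $d$ odd, and let $p>2r$ split completely in $K$. Then:
\begin{enumerate}[label=(\alph*)]
\item the span of $\AJ(\CH^i(Y)_{\hom})$ contains an infinite-dimensional subspace of $\cH(H)$;
\item $\CH^i(Y)_{\hom}$ has infinite rank modulo the images, under all correspondences, of homologically trivial cycles of dimension less than $r-1$.
\end{enumerate}
\end{theorem}

\begin{proof}
If $m=1$, then $H$ is a twist of the first homology of a CM abelian variety. That variety has infinite rank over $\Qb$ \cite{FJ}, and (a) follows from Kummer theory.

Let $m\geq3$, and let $\xi$ be a Galois character occurring in $H\otimes\Qb_p(i)$. By the main theorem of complex multiplication, $\xi$ comes from a Hecke character of weight $-1$ whose infinity type is induced from $K$. So there are a CM type $\Phi$ and exponents $k$ as in Section \ref{s:def}, with maximum $m$, such that $V_\chi$ agrees with $\xi$ on an open subgroup for every symplectic $\chi$ of type $(k;k)$.

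Let $\chi$ be as in Proposition \ref{p:simple}, and take $B$ and $Z$ from Theorem \ref{t:rank one}. The composite
\[
H^{2g-m}(B,\Qb_p(g-r+1))\longrightarrow V_\chi\cong\xi\subset H^{2i-1}(Y,\Qb_p(i))
\]
is induced by a cycle. Applying that cycle to $Z$, we find a nonzero element of $H^1(E,V_\chi)\subset\varinjlim_LH^1(L,\xi)$ in the span of the Abel--Jacobi image.

Fix one such character $\chi_0$. Identifying $\xi$ with $V_{\chi_0}$ gives an action of $\operatorname{Gal}(\Qb/E)$ on $\varinjlim_LH^1(L,\xi)$. By inflation and restriction, $H^1(E,V_\chi)$ is the eigenspace for $\chi_0/\chi$. So the classes attached to the infinitely many $\chi$ are linearly independent. This proves (a).

A homologically trivial cycle of dimension $j<r-1$ on a smooth projective variety has its class in homology of degree $2j+1<m$. That Hodge structure has level less than $m$, so it has no nonzero map to a twist of $H$. Thus the cycles factored out in (b) have zero component in $\cH(H)$, and (b) follows from (a).
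\end{proof}

The subgroups factored out in (b) are the steps of Nori's filtration \cite{No}. For $r\geq2$ they contain the algebraically trivial cycles, so our cycles are independent in the Griffiths group.

\section{An example: Fermat hypersurfaces}\label{s:ex}

Let $Y_N^m$ be the hypersurface $x_0^N+\dots+x_{m+1}^N=0$, with $m=2r-1$. By the inductive structure of Shioda and Katsura \cite{SK}, its cohomology is spanned by the images of correspondences from powers of the Jacobian of the Fermat curve. So it is of CM type, and all its reflex fields lie in $\QQ(\zeta_N)$. If $N$ is a power of a prime $\ell\equiv3\pmod4$, then every CM subfield of $\QQ(\zeta_N)$ has degree $2$ modulo $4$. Also, $Y_N^m$ has a holomorphic $m$-form as soon as $N\geq m+2$. Theorem \ref{t:main} therefore gives:

\begin{corollary}
Let $N$ be a power of a prime $\ell\equiv3\pmod4$.
\begin{enumerate}[label=(\alph*)]
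\item Every simple factor of $H^m(Y_N^m,\QQ)$ carries infinitely many independent homologically trivial cycles over $\Qb$.
\item If $N\geq m+2$, then $\CH^r(Y_N^m)_{\hom}$ has infinite rank modulo the images of all homologically trivial cycles of dimension less than $r-1$.
\end{enumerate}
\end{corollary}

Take $N=7$ and $m=5$. The characters $(t,\dots,t)$ of $\mu_7^7$, for $1\leq t\leq6$, cut out a simple Hodge structure with Hodge numbers $(1,1,1,1,1,1)$. Here $K=\QQ(\zeta_7)$ and $k=(5,3,1)$. We may choose $p=29$, $\delta=\sqrt{-7}$ and $D=103$, so that $F=\QQ(\zeta_7+\zeta_7^{-1},\sqrt{721})$. The cycles on $Y_7^5$ then come from the special surfaces in five-dimensional compact ball quotients attached to $\QQ(\zeta_7,\sqrt{-103})/F$.

\end{document}
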